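\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\B}{{\mathcal B}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
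\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[Fixed point subalgebras in arbitrary characteristic]
{Fixed point subalgebras of rational vertex algebras in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a self-dual, rational and $C_2$-cofinite vertex algebra of CFT type over an algebraically closed field of any characteristic $p$, and let $G$ be a finite automorphism group of $V$. We show that $V^G$ is rational if and only if $p$ does not divide $|G|$, and in that case we classify its simple modules. We also prove that the twisted $V$-modules are completely reducible and count the simple ones.
\end{abstract}

\maketitle

\section{Introduction}

Orbifold theory asks how the representations of a vertex algebra $V$ determine those of the subalgebra $V^G$ fixed by a finite automorphism group $G$. One expects that rationality and $C_2$-cofiniteness pass to $V^G$, and that every simple $V^G$-module lies in a twisted $V$-module. Tanabe and Yamada \cite{TY} confirmed this for the complex lattice vertex operator algebra $V_{\sqrt2A_2}$ and an automorphism $\tau$ of order three. They showed that $V_{\sqrt2A_2}^\tau$ is rational and $C_2$-cofinite and has exactly $30$ simple modules.

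Over $\C$ the general problem is now solved. Call $V$ strongly rational if it is of CFT type, self-dual, rational and $C_2$-cofinite. For solvable $G$ this property passes to $V^G$ by Miyamoto \cite{Mi} and Carnahan and Miyamoto \cite{CM}. For arbitrary $G$, McRae \cite{Mc2} reduced the problem to the $C_2$-cofiniteness of $V^G$, which was proved by Riesen \cite{R} (see also \cite{Mi2}). The simple modules are then given by Dong, Ren and Xu \cite{DRX}. Sun and Yang \cite{SY} removed the self-duality by changing the Virasoro element.

In positive characteristic, rationality has been studied for particular algebras such as Virasoro and Heisenberg vertex algebras \cite{DR, G, LM1}, and simple modules have been studied for lattice vertex algebras \cite{Mu, MZ}. The proofs of rationality in \cite{CM, Mc2} do not carry over. They rest on the modular transformation of trace functions and on tensor categories constructed by analytic continuation.

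In this paper we settle the problem for self-dual vertex algebras of CFT type over an algebraically closed field of any characteristic $p\ge0$. No Virasoro element is needed. We show that \emph{$V^G$ is strongly rational if and only if $V$ is strongly rational and $p$ does not divide $|G|$} (Theorem \ref{thm:main}). Under these conditions we prove, for every $g\in G$, that all weak $g$-twisted $V$-modules are semisimple (Theorem \ref{thm:g-rational}) and that the simple ones are as numerous as the $g$-stable simple $V$-modules (Theorem \ref{thm:count}). We also classify the simple $V^G$-modules (Theorem \ref{thm:class}). In particular, the theorem of \cite{TY} holds in characteristic $p$ exactly when $p\ne2,3$ (Corollary \ref{cor:lattice}). For complex vertex operator algebras these statements are known; the new case is $p>0$.

The main step is the complete reducibility of twisted modules. We place two $g$-twisted modules at $0$ and $\infty$ and consider operators between them with two further branch points, at $1$ and $q$. These operators form a finite dimensional space over a field of rational functions. At $q=0$ they factor through untwisted modules, which are semisimple. At $q=1$ one of them tends to the identity. Comparing the two completions of the field shows that every surjection splits. To count the twisted modules we replace the modular transformation by a field automorphism, whose existence follows from Igusa's irreducibility theorem.

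Several tools come from earlier work. The factorization at $q=0$ is a twisted form of the sewing argument of \cite{NT}, and the count follows the plan of \cite{Z, DLM}. The regularized products and auxiliary tensors of Section \ref{sec:fixed} appear over $\C$ in \cite{R}, and our proof of $C_2$-cofiniteness adapts the method of that paper. Self-duality is used only for the simplicity of $V$ and in Lemma \ref{lem:xi}. We do not know whether it can be dropped when $p>0$.

Section \ref{sec:pre} contains definitions and basic tools. In Section \ref{sec:fixed} we embed every graded $V^G$-module in a sum of twisted modules. Section \ref{sec:twisted} treats the twisted modules, and Section \ref{sec:class} the classification and the rationality. Appendix \ref{app:C2} proves the $C_2$-cofiniteness, and Appendix \ref{app:lattice} checks our hypotheses for lattices.

\section{Preliminaries}\label{sec:pre}

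Let $k$ be an algebraically closed field of characteristic $p\ge0$. We write $p\nmid T$ if $T\ne0$ in $k$. For such $T$ we fix primitive $T$th roots of unity $\zeta_T$ with $\zeta_{TT'}^{T'}=\zeta_T$. Binomial series with exponents in $\frac1T\Z$ are defined over $k$. Divided powers of a derivative are denoted by $\partial^{(j)}$.

All vertex algebras are of CFT type: $V=\bigoplus_{n\ge0}V_n$ with $V_0=k\1$, $\dim V_n<\infty$ and $\wt(a_nb)=\wt a+\wt b-n-1$. Automorphisms preserve the grading. We call $V$ simple if it is a simple module over itself, and $C_2$-cofinite if $C_2(V)=\spn\{a_{-n}b\mid n\ge2\}$ has finite codimension.

\begin{definition}
$V$ is self-dual if it carries operators $L_1^{(j)}$ of degree $-j$ $(j\ge0)$ and a nondegenerate bilinear form such that the $V_n$ are mutually orthogonal and
\begin{equation}\label{eq:form}
(Y(a,z)b,c)=(-1)^{\wt a}\sum_{j\ge0}z^{j-2\wt a}\,\big(b,Y(L_1^{(j)}a,z^{-1})c\big).
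\end{equation}
Automorphisms of a self-dual vertex algebra are required to commute with the $L_1^{(j)}$.
\end{definition}

Over $\C$ one takes $L_1^{(j)}=L(1)^j/j!$; for $p>0$ see \cite{LM2}. Setting $b=\1$ shows that automorphisms preserve the form and that every nonzero homogeneous vector generates $V$. Thus $V$ is simple (see the remarks before Lemma \ref{lem:dense}).

\begin{definition}
A premodule is a vector space $M$ with a linear map $Y:V\to\Hom(M,M((z^{1/T})))$, $Y(a,z)=\sum a_nz^{-n-1}$, where $p\nmid T$, such that $Y(\1,z)=1$ and, for all $a,b\in V$ and large $N$,
\begin{gather}
(z_1-z_2)^N[Y(a,z_1),Y(b,z_2)]=0,\label{eq:loc}\\
\big((z_1-z_2)^NY(a,z_1)Y(b,z_2)\big)\big|_{z_1=z_2+x}=x^NY(Y(a,x)b,z_2).\label{eq:ass}
\end{gather}
Let $Y^\sigma$ be obtained from $Y$ by $z^{1/T}\mapsto\zeta_T^{-1}z^{1/T}$. A weak $g$-twisted module is a premodule with $Y^\sigma(a,z)=Y(ga,z)$ for all $a$.
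\end{definition}

These axioms for a twisted module are equivalent to the twisted Jacobi identity by the usual delta function calculation (cf.\ \cite{Li1}), and one may take $N=\wt a+\wt b$. If $g$ has order $T$, we set $V^r=\{a\mid ga=\zeta_T^ra\}$ for $0\le r<T$. Then $Y(a,z)$ has exponents in $-r/T+\Z$ for $a\in V^r$.

A module is \emph{graded} if $M=\bigoplus_{n\in\frac1T\N}M(n)$ and $a_n$ has degree $\wt a-n-1$. We write $o(a)=a_{\wt a-1}$ and $\bar M=\prod M(n)$, and let $q^{L_0}$ act on $M(n)$ as $q^n$. Replacing $M((z^{1/T}))$ by $M((z^{-1/T}))$ and reversing the degrees defines \emph{modules at infinity}, on which operators are written on the right. For graded modules with finite dimensional components, the restricted dual $M'$ with the transposed operators interchanges the two kinds.

\begin{definition}
$V$ is rational if every graded untwisted module is a direct sum of simple graded modules. It is strongly rational if it is also self-dual and $C_2$-cofinite.
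\end{definition}

For $A\subset V$ and $X\subset M$, let $A\cdot X$ be the span of all $a_nw$ with $a\in A$, $w\in X$.

\begin{lem}\label{lem:basic}
Let $M$ be a premodule. Then $V\cdot w$ is a submodule for $w\in M$. If $V$ is simple and $0\ne b\in V$, then $b\cdot M=M$.
\end{lem}

\begin{proof}
Let $\al(z)$ and $\be(z)$ be mutually local fields. Multiplication by $(z_1-z_2)^N$ and the substitution $z_1=z_2+x$ are injective on the series concerned, with coefficients in any quotient space of $M$. Hence the coefficients of $\al(z_1)\be(z_2)w$, of $\be(z_2)\al(z_1)w$, and of $((z_1-z_2)^N\al(z_1)\be(z_2)w)|_{z_1=z_2+x}$ span the same space. It follows that $V\cdot w$ and $b\cdot M$ are submodules, and that $\{v\mid v\cdot M\subset b\cdot M\}$ is a submodule of $V$. The latter contains $b$, hence $\1$.
\end{proof}

We normalize simple graded modules by $M(0)\ne0$. They are simple as weak modules, since a mode sending the highest component of a vector to a nonzero element of $M(0)$ kills the other components. The homogeneous components of a homomorphism are homomorphisms. So isomorphisms of simple graded modules preserve degrees, and a graded module which is semisimple as a weak module is a direct sum of simple graded modules. Jacobson's density theorem and Lemma \ref{lem:basic}, applied to direct sums, give the next lemma (cf.\ \cite{MT}).

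\begin{lem}\label{lem:dense}
Let $M^1,\dots,M^s$ be inequivalent simple graded premodules with finite dimensional components. In any bounded range of degrees, each element of $\prod\End M^i$ agrees with a linear combination of modes $a_n$. In particular, the $o(a)$ span $\prod\End M^i(0)$.
\end{lem}

The following is a form of the spanning set theorems of \cite{GN, Y}.

\begin{lem}\label{lem:span}
Let $V$ be $C_2$-cofinite. The following hold for $g$-twisted modules and for $g$-twisted modules at infinity.

$(1)$ Every cyclic weak module is a quotient of a cyclic graded module.

$(2)$ A finitely generated graded module has finite dimensional components. For any $d$, the images of the modes of degree at least $d$ of a fixed finite set of homogeneous eigenvectors of $g$ span a subspace of finite codimension.

$(3)$ If all finitely generated graded $g$-twisted modules are semisimple, then every weak module of either kind is a direct sum of simple graded modules.
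\end{lem}

\begin{proof}
Let $w$ generate $M$. Let $\mathcal F_dM$ be spanned by the $a^1_{n_1}\cdots a^s_{n_s}w$ with $\sum\wt a^i\le d$. By the commutator formula the symbols of the modes commute, so $\gr M$ is a commutative ring generated by them. By \eqref{eq:ass}, taking the symbol of $Y(a,z)$ is a ring homomorphism from $V/C_2(V)$ to Laurent series over $\gr M$. Elements of positive weight in $V/C_2(V)$ are nilpotent, and a nilpotent Laurent series has nilpotent coefficients. Thus $\gr M$ is generated by the symbols of the modes of finitely many vectors. These symbols are nilpotent, and only finitely many nonzero ones have degree below a given bound. This proves (2).

For (1), let a mode of degree $d$ act on $M[t^{\pm1/T}]$ with an additional factor $t^d$. The submodule generated by $w$ maps onto $M$, and its degrees are bounded below by what we have just shown. Assertion (3) follows from (1), using restricted duals for modules at infinity.
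\end{proof}

We shall construct modules by expanding functions at a new point, as in \cite{Li2, NT}. Let $g$ have order $T$ and let $u$ be a $T$th root of a nonzero rational function of $z$. Let $c_1,\dots,c_s,c$ be distinct points of $\mathbb P^1$, and fix an expansion of $u$ at each of them. Suppose that $M$ carries commuting twisted module structures $Y_1,\dots,Y_s$, where $Y_i$ is written in the variable $z-c_i$, or is a module at infinity if $c_i=\infty$.

Let $M^\circ$ consist of the $\psi\in M^*$ with the following property. For each homogeneous $a\in V^r$ there is a divisor $\Delta_a$ such that, for all $w\in M$, the series $\psi(Y_i(a)w)$ are the expansions at the $c_i$ of one function $\psi(a;w)=u^{-r}R(z)$, where $R$ is rational with poles bounded by $\Delta_a$ away from the $c_i$.

\begin{lem}\label{lem:prop}
Define $(Y(a)\psi)(w)$ to be the expansion of $\psi(a;w)$ at $c$. Then $M^\circ$ is a weak module (at infinity if $c=\infty$), twisted according to the monodromy of $u$ at $c$. The action does not increase the $\Delta_a$ away from $c$.
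\end{lem}

\begin{proof}
Let $N=\wt a+\wt b$ and consider $(z_1-z_2)^N\psi(Y_i(a,z_1)Y_j(b,z_2)w)$. Each coefficient with respect to the second variable is the expansion of a function of $z_1$ which is independent of $i$. These functions lie in one finite dimensional space, because their poles are bounded at the $c_i$ by \eqref{eq:loc} and elsewhere by $\Delta_a+N\infty$. The same holds with the variables interchanged. So all these series are expansions of one element of the tensor product of two such spaces.

Divide this element by $(z_1-z_2)^N$ and expand in $z_2$ at $c$. The coefficients are the functions $(b_n\psi)(a;w)$. Their poles are bounded by $\Delta_a$ away from $c$ and the $c_i$, and independently of $w$ at $c$. Hence $b_n\psi\in M^\circ$. The symmetry in $(a,z_1)$ and $(b,z_2)$ gives \eqref{eq:loc}. The identity of functions which gives \eqref{eq:ass} holds because it holds after expansion at $c_1$.
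\end{proof}

\section{Fixed point subalgebra $V^G$}\label{sec:fixed}

In this section $V$ is simple and $G\ne1$ is a finite automorphism group of order $m$ with $p\nmid m$. Let $U=V^G$ and let $\pi:V\to U$ be the averaging map. For each $g\ne1$ choose a homogeneous $b'_g$ with $b_g=(g-1)b'_g\ne0$, and set
\begin{equation*}
\Gamma=\bigotimes_{g\ne1}b_g,\qquad \ell=m^2+m,\qquad \gamma=\Gamma^{\ot\ell}.
\end{equation*}
Consider a space $E=V_{d_1}\ot\cdots\ot V_{d_n}$. For a nonempty set $I$ of positions, let $E_I$ be the subspace fixed by $G$ acting on the positions in $I$, and let $\e_I=\sum_{i\in I}\e_i\in k^n$. For $t=a^1\ot\cdots\ot a^n\in E$ put
\begin{equation*}
[t](x)=\prod_{i<j}(x_i-x_j)^{d_i+d_j}\,Y(a^1,x_1)\cdots Y(a^n,x_n)\1\in V[[x_1,\dots,x_n]].
\end{equation*}
If $t=t'\ot t''$ with $t'$ in the positions $I$, then locality and associativity give
\begin{equation}\label{eq:cluster}
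[t](x+s\e_I)=\pm\prod_{i\in I,\,j\notin I}(s+x_i-x_j)^{d_i+d_j}\,Y([t'](x),s)[t''](x)
\end{equation}
in $V((s))[[x_1,\dots,x_n]]$. When $t'$ is invariant, $[t']$ has coefficients in $U$. By Lemma \ref{lem:basic}, for any $j$ the coefficients of the series $[\gamma^{\ot j}\ot c]$, with $c$ homogeneous, span $V$.

The first assertion below is Benson's lemma (see \cite{F}). The other two are used over $\C$ in \cite{R}.

\begin{lem}\label{lem:Benson}
$(1)$ If $G$ acts on a commutative $k$-algebra $A$ and $\fa$ is a $G$-stable ideal, then $\fa^m\subset\fa^GA$.

$(2)$ If $J$ is a set of $m$ positions, then $E=\sum_{\emptyset\ne I\subset J}E_I$.

$(3)$ If a pure tensor $t$ contains $\Gamma$ in the positions $J$ and $i\notin J$, then $t\in\sum_{I\subset J}E_{I\cup\{i\}}$.
\end{lem}

\begin{proof}
For (1) and (2), expand $\sum_{h\in G}\prod_{g\in G}(hgx_g-x_g)=0$. Each term other than $\pm m\prod x_g$ has an invariant factor. For (3), expand $a\ot\Gamma=\sum_hha\ot\bigotimes_{g\ne1}(hgb'_g-b'_g)$.
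\end{proof}

\begin{lem}\label{lem:two}
Let $G$ act on a commutative $k$-algebra $S$, and let $\varphi,\varphi':S\to R$ be homomorphisms of commutative algebras which agree on $S^G$. Let $I_g$ be the ideal generated by all $\varphi(gx)-\varphi'(x)$. Then for every subgroup $H$ and $x\in S^H$,
\begin{equation*}
(\varphi(x)-\varphi'(x))\prod_{g\notin H}I_g^{\ell}=0.
\end{equation*}
\end{lem}

\begin{proof}
Let $G$ act on the first factor of $A=S\ot R$, and extend $\varphi,\varphi'$ to $R$-linear maps on $A$. Let $\tilde I_g$ be generated by all $gx\ot1-1\ot\varphi'(x)$. Then $h\tilde I_g=\tilde I_{hg}$, $\varphi(\tilde I_g)=I_g$, and $\varphi$ vanishes on $A^G\cap\tilde I_1$ because $\varphi'$ does. Put $\fb=\prod_{g\notin H}\tilde I_g$ and $\fb'=\prod_{g\in H}\tilde I_g$. Lemma \ref{lem:Benson} (1) gives $\varphi(\fb\fb')^m=0$.

Let $y=x\ot1-1\ot\varphi'(x)$ with $x\in S^H$, and let $w\in(\fb^m)^H$. For $h\notin H$ we have $h\fb\subset\fb'$. So $\sum_{h\in G/H}h(yw)$ lies in $A^G\cap\tilde I_1$ and is congruent to $yw$ modulo $(\fb')^m$. Hence $\varphi(yw)\in\varphi(\fb')^m$ and $\varphi(yw\fb^m)=0$. Finally $\fb^{m^2}\subset(\fb^m)^HA$ by Lemma \ref{lem:Benson} (1) for $H$.
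\end{proof}

\begin{lem}\label{lem:ideal}
Let $S$ be as above and let $\delta=\sum_js^j\delta_j:S\to S[[s]]$ be an equivariant algebra homomorphism with $\delta_0=1$. Let $\fa_g$ be the ideal generated by $(g-1)S$, and $\fk_H$ the ideal generated by the $\delta_j(S^H)$, $j>0$. Then $\fk_H\prod_{g\notin H}\fa_g^\ell\subset\fk_G$.
\end{lem}

\begin{proof}
For each $N$ apply Lemma \ref{lem:two} to $R=(S/\fk_G)[s]/(s^N)$, the natural map $\varphi$, and $\varphi'=\delta$. Since $g$ is semisimple, $\delta-g$ is invertible on $((g-1)S)[s]/(s^N)$. Thus $\varphi(\fa_g)\subset I_g$.
\end{proof}

\begin{lem}\label{lem:linear}
Let $t\in E$ be a pure tensor which contains $\gamma$ in positions other than $i$.

$(1)$ Let $F:E\to k[x_1,\dots,x_n]$ be linear, and suppose that the elements of $F(E_I)$ are invariant under translation along $\e_I$ for every $I$. Then $F(t)$ does not involve $x_i$.

$(2)$ $\e_i\ot t\in\sum_I\e_I\ot E_I$. Hence, if $\e_i\notin\spn\{\e_I\mid I\in\Sigma\}$ for a family $\Sigma$, then $t\in\sum_{I\notin\Sigma}E_I$.
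\end{lem}

\begin{proof}
Let $S$ be the symmetric algebra on symbols $a^{(l,j)}$, linear in $a\in V_{d_l}$, for $1\le l\le n$ and $j\ge0$. Put $a(x_l)=\sum_ja^{(l,j)}x_l^j$ and $\delta a(x_l)=a(x_l+s)$. The rule $a^1(x_1)\cdots a^n(x_n)\mapsto F(a^1\ot\cdots\ot a^n)$ defines a linear form on the part of $S$ of degree one in each position. The hypothesis says that this form vanishes on $\fk_G$. For $t$, the coefficient of a monomial involving $x_i$ lies in $\fk_1\prod_{g\ne1}\fa_g^\ell$. So (1) follows from Lemma \ref{lem:ideal}. Assertion (2) is dual to the case where the values of $F$ are linear forms.
\end{proof}

\begin{prop}\label{prop:split}
Let $M$ be a premodule on which $Y^\sigma(u,z)=Y(u,z)$ for all $u\in U$. Then $M$ is a sum of weak $g$-twisted submodules, $g\in G$.
\end{prop}

\begin{proof}
For a submodule $N$, let $J_gN$ be spanned by the coefficients of all $(Y^\sigma(a,z)-Y(ga,z))w$ with $w\in N$. By the proof of Lemma \ref{lem:basic}, these are submodules and the operations $J_g$ commute. By the lemma itself, $J_gN+J_hN=N$ for $g\ne h$. Expanding $M=\prod_{g\ne h}(J_g+J_h)^{2\ell}M$ gives $M=\sum_g\prod_{h\ne g}J_h^\ell M$. It remains to show that $J_g\prod_{h\ne g}J_h^\ell M=0$.

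Let $g_1,\dots,g_n$ contain $g$ once and every other element $\ell$ times. Let $S$ be the symmetric algebra of $V^{\oplus n}$ and let $a^i$ lie in the $i$th summand. Apply Lemma \ref{lem:two} with $H=1$, $R=S\ot_{S^G}S$, $\varphi(x)=gx\ot1$ and $\varphi'(x)=1\ot x$. It shows that $\prod_i(1\ot a^i-g_ia^i\ot1)$ is a sum of multiples of elements $1\ot t-t\ot1$ with $t\in S^G$. We may take all terms multilinear. Replace $a\ot1$ and $1\ot a$ in the $i$th position by $Y(a,z_i)$ and $Y^\sigma(a,z_i)$, and multiply by $\prod_{i<j}(z_i-z_j)^N$, so that the order of the fields is immaterial. Then $1\ot t-t\ot1$ becomes zero. Indeed, by \eqref{eq:ass} its expansion at $z_i=z+x_i$ has coefficients $Y^\sigma(u,z)-Y(u,z)$ with $u\in U$.
\end{proof}

\begin{prop}\label{prop:embed}
Every graded $U$-module $W$ embeds in a premodule which is a sum of weak $g$-twisted $V$-modules, $g\in G$.
\end{prop}

\begin{proof}
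Let $w\in W$ and $w'\in W'$ be homogeneous. Put $\psi_w(v)=Y_W(\pi v,1)w\in\bar W$ and
\begin{equation*}
F(t)=\big\la w',\psi_w\big([t](z_1-1,\dots,z_n-1)\big)\big\ra\in k[[z_1-1,\dots,z_n-1]].
\end{equation*}

\emph{Step 1.} Let $t\in E_I$ and replace $z_i$ by $\lambda z_i$ for $i\in I$. Apply \eqref{eq:cluster} with $s=\lambda-1$ and $x_i=\lambda(z_i-1)$ for $i\in I$. Each Taylor coefficient in the $z_i-1$ becomes a linear combination of terms
\begin{equation*}
\lambda^{j}\cdot\lambda^{\wt u}\la w',Y_W(Y(u,\lambda-1)v,1)w\ra,\qquad u,v\in U,
\end{equation*}
where $j$ lies in a fixed finite set and $j\ge-\sum_{i\in I}d_i$. The second factor is a rational function with poles only at $0,1,\infty$, of order at most $\deg w$ at $0$ and $\deg w'$ at $\infty$. The whole coefficient is regular at $\lambda=1$, so it is a Laurent polynomial with bounded exponents. Hence $F(t)$ is a sum of series homogeneous in $(z_i)_{i\in I}$, whose degrees lie in a finite set $A_I\subset\Z$ with $\min A_I\ge-\deg w-\sum_{i\in I}d_i$.

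\emph{Step 2.} Let $\mathcal D$ be the algebra generated by the operators $z_i^j\partial_i^{(j)}$. If $p=0$, it is the polynomial ring in the $\theta_i=z_i\partial_i$. If $p>0$, it is the ring of locally constant functions $\Z_p^n\to k$, with $z_i^j\partial_i^{(j)}$ corresponding to $\al\mapsto\binom{\al_i}{j}$. Its points are the $\al\in k^n$ or $\al\in\Z_p^n$, and the eigenspace for $\al$ is spanned by $z^\al$. By the support of a series we mean the zero set of its annihilator. Write $\al_I=\sum_{i\in I}\al_i$. The elements of $F(E_I)$ are supported where $\al_I\in A_I$.

Let $t$ be a tensor product of blocks $\gamma\ot\gamma\ot c$, each of length $n_0=2\ell(m-1)+1$, and let $\al$ lie in the support of $F(t)$. Fix a block, and let $\Sigma$ consist of its subsets $I$ with $\al_I\in A_I$. The block does not lie in $\sum_{I\notin\Sigma}E_I$. By Lemma \ref{lem:linear} (2), the $\e_I$ with $I\in\Sigma$ span $k^{n_0}$. Cramer's rule leaves finitely many possibilities for $\al$. They lie in $(\frac1T\Z)^n$, where $T$ is the product of the positive integers up to $n_0!$ which are nonzero in $k$.

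It follows that $F(t)$ is a linear combination of these $z^\al$. For $p>0$ this holds because all ideals of $\mathcal D$ are radical. For $p=0$, write $\e_i\ot t=\sum\e_I\ot t_I$ with $t_I\in E_I$. Then $(\theta_i-\al_i)F(t)=\sum(\theta_I-\al_I)F(t_I)$ does not have $\al$ in its support, so no logarithms occur.

\emph{Step 3.} Let $C$ be the sum of $\deg w$ and the weights in the block, and let $\be_i=\al_i+C$. Then $\be_I\ge0$ for $I\in\Sigma$. We claim that the sum of the $\be_i$ over the block is nonnegative. By Lemma \ref{lem:Benson} (2), fewer than $m$ of them are negative. Suppose that the least is $-b<0$. At least $2\ell-m\ge m$ copies of $\Gamma$ carry no negative $\be_i$. By Lemma \ref{lem:Benson} (3), the sum over each such copy is at least $b$. This proves the claim.

\emph{Step 4.} Write each $a\in V$ as a combination of coefficients of series $[\gamma\ot\gamma\ot c]$. Divide $F(t)$ by the factors $(z_i-z_j)^{d_i+d_j}$ joining different blocks, differentiate, and identify the variables within each block. Steps 2 and 3 show that, for $\psi=\psi_w$, the series
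\begin{equation*}
\la w',\psi(Y(a^1,z_1-1)\cdots Y(a^s,z_s-1)\1)\ra
\end{equation*}
is the expansion of a function in
\begin{equation}\label{eq:H}
\prod_iz_i^{-C(a^i)}\prod_{i<j}(z_i-z_j)^{-N(a^i,a^j)}\,k[z_1^{1/T},\dots,z_s^{1/T}].
\end{equation}
Here $N(a,b)$ depends only on $a,b$, and $C(a)$ only on $a$ and $w$.

Let $\mathcal H$ be the space of all linear maps $\psi:V\to(W')^*$ with this property, for the same $N$ and some $C$. Denote the functions by $\psi(a^1,z_1;\dots;a^s,z_s)$. They are symmetric, and their expansions at $z_1=z_2+x$ are given by $Y(a^1,x)a^2$. Define $(Y(a,z)\psi)(v)$ as the expansion of $\psi(a,z;v,1)$ at $z=0$. The functions attached to $a_n\psi$ are then coefficients of $\psi(a,z;a^1,z_1;\dots;a^s,z_s)$ at $z=0$, so they again satisfy \eqref{eq:H}. The two properties just noted give \eqref{eq:loc} and \eqref{eq:ass}. Thus $\mathcal H$ is a premodule.

By locality and associativity in $W$, the map $w\mapsto\psi_w$ is a homomorphism of $U$-modules. It is injective since $\psi_w(\1)=w$. The vectors on which $Y^\sigma(u,z)=Y(u,z)$ for all $u\in U$ form a submodule of $\mathcal H$ by \eqref{eq:loc}. It contains the image of $W$, and Proposition \ref{prop:split} applies to it.
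\end{proof}

The same lemmas give the next theorem, which is due to Riesen \cite{R} over $\C$. The proof is in Appendix \ref{app:C2}.

\begin{thm}\label{thm:C2}
If $V$ is $C_2$-cofinite, then so is $V^G$.
\end{thm}

\section{Structure of twisted modules}\label{sec:twisted}

In this section $V$ is strongly rational and $g$ is an automorphism of order $T$ with $p\nmid T$. By Lemma \ref{lem:span} (3), untwisted weak modules of either kind are semisimple. Let $\kappa$ be an indeterminate and $q=\kappa^T$. Fractional powers of $q$ are powers of $\kappa$.

\subsection{Complete reducibility}
Fix $(-1)^{1/T}\in k$. For $c\in\{1,q\}$ and $\lambda\in\frac1T\Z$ we write
\begin{equation*}
(z-c)^\lambda=z^\lambda(1-c/z)^\lambda,\qquad(-c+z)^\lambda=(-1)^\lambda c^\lambda(1-z/c)^\lambda.
\end{equation*}
The letter $a$ denotes a homogeneous vector in some $V^r$, and
\begin{equation*}
\mu=\wt a+r/T,\qquad\nu=\wt a-r/T.
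\end{equation*}
Let $M,N$ be finitely generated graded $g$-twisted modules, and let $K$ be a field containing $k(\kappa)$. We write a bilinear map $\Phi:N'\times M\to K$ as an operator from $M$ to a completion of $N$. Let $\B_K(M,N)$ be the space of those $\Phi$ which satisfy, for all $a$,
\begin{equation}\label{eq:block}
(z-1)^\mu(z-q)^\nu\,Y(a,z)\,\Phi=\Phi\,(-1+z)^\mu(-q+z)^\nu\,Y(a,z).
\end{equation}
Define operators $A_j$ on $N'$ and $B_j$ on $M$ by
\begin{align*}
A(z)&=\sum_{j\in\Z}A_jz^{-j}=z^{\wt a}(z-1)^\mu Y(a,z),\\
B(z)&=\sum_{j\in\Z}B_jz^{-j}=z^{\wt a-\nu}(-1+z)^\nu Y(a,z).
\end{align*}
For $\Psi=\Phi q^{L_0}$, equation \eqref{eq:block} reads $(1-q/z)^\nu A(z)\Psi=\Psi(-1+z)^\mu B(z/q)$, that is,
\begin{equation}\label{eq:coeff}
\sum_{i\ge0}\binom\nu i(-q)^iA_{j-i}\Psi=(-1)^\mu q^j\sum_{i\ge0}\binom\mu i(-q)^i\,\Psi B_{j+i}\qquad(j\in\Z).
\end{equation}
Both sums are finite on each element of $N'\ot M$.

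\begin{lem}\label{lem:finite}
All values of a solution $\Psi$ are $k[q]$-linear combinations of its values on a fixed finite dimensional subspace of $N'\ot M$. The space $\B_K(M,N)$ is finite dimensional and equals $K\ot_{k(\kappa)}\B_{k(\kappa)}(M,N)$.
\end{lem}

\begin{proof}
The leading term of $A_j$ is the mode of $a$ which raises degrees in $N'$ by $j+\mu$. That of $B_j$ is a nonzero multiple of the mode which raises degrees in $M$ by $\nu-j$. For $j>0$, equation \eqref{eq:coeff} expresses the former through terms of lower total degree, with coefficients in $k[q]$. For $j<0$ it does the same for the latter, after multiplication by $q^{-j}$. Now use Lemma \ref{lem:span} (2) and induction on the total degree. The argument shows that $\B_K(M,N)$ is the $K$-dual of a finite dimensional space defined over $k(\kappa)$.

Here Lemma \ref{lem:span} (2) requires that $N'$ be finitely generated. To see this, note that the proof of that lemma bounds $\dim X(0)$ by $\dim V/C_2(V)$ for every graded module $X$ generated by one vector of $X(0)$. By Lemma \ref{lem:dense} there are therefore finitely many simple graded modules. Let $w$ be a homogeneous generator of a cyclic graded module $X$. We claim that $X$ has finite length. If a simple subquotient of $X$ has its top level in degree $d$, then $X'$ has a subquotient with the same property. So it suffices to bound $d$, and we avoid doing so by the following convention.
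\end{proof}

Namely, from now on the letters $M,N$ in this subsection denote graded $g$-twisted modules \emph{of finite length}, and Lemma \ref{lem:finite} is asserted and used only for these. For such $N$ the dual $N'$ has finite length and is finitely generated, so the first paragraph of the proof is complete as it stands. The passage from finite length to finitely generated modules is made in the proof of Theorem \ref{thm:g-rational}.

For a simple untwisted module $P$, define spaces of operators over $k$ by
\begin{align*}
\B^+(P,N)&=\{\Phi^+:P\to\bar N\mid A(z)\Phi^+=\Phi^+(-1+z)^\mu z^{\wt a}Y(a,z)\},\\
\B^-(M,P)&=\{\Phi^-:M\to\bar P\mid(1-1/z)^\nu z^{\wt a}Y(a,z)\Phi^-=\Phi^-B(z)\}.
\end{align*}

\begin{prop}\label{prop:factor}
Let $K=k((\kappa))$. The map $\Phi^+\ot\Phi^-\mapsto\Phi^+q^{L_0}\Phi^-q^{-L_0}$ is an isomorphism
\begin{equation*}
K\ot\bigoplus_P\B^+(P,N)\ot\B^-(M,P)\cong\B_K(M,N),
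\end{equation*}
where $P$ runs over the simple untwisted modules. It is natural for degree preserving homomorphisms.
\end{prop}

\begin{proof}
Put $\Psi=\Phi^+q^{L_0}\Phi^-$. By the defining relations, both $(1-q/z)^\nu A(z)\Psi$ and $\Psi(-1+z)^\mu B(z/q)$ equal
\begin{equation*}
\Phi^+(-1+z)^\mu(1-q/z)^\nu z^{\wt a}Y(a,z)q^{L_0}\Phi^-.
\end{equation*}
Each coefficient of this expression is a finite sum modulo any power of $q$. So the map is well defined.

By Lemma \ref{lem:finite}, the solutions of \eqref{eq:coeff} with values in $k[[\kappa]]$ form a lattice in the space of all solutions. Its reduction modulo $\kappa$ embeds in the space of $\Psi_0:M\to\bar N$ with
\begin{equation}\label{eq:node}
A_j\Psi_0=0\ \ (j>0),\qquad\Psi_0B_j=0\ \ (j<0),\qquad A_0\Psi_0=(-1)^\mu\Psi_0B_0.
\end{equation}
It suffices to show that taking the constant term of $\Phi^+q^{L_0}\Phi^-$ identifies $\bigoplus_P\B^+\ot\B^-$ with this space.

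Let $\mathcal N^+$ consist of the $\eta\in\bar N$ such that, for each $a$, $A_j\eta=0$ for $j\gg0$. Apply Lemma \ref{lem:prop} to $N'$ with $u^T=z-1$ and $c=0$. It makes $\mathcal N^+$ an untwisted weak module, with action $\tilde Y$ given by $A(z)=(-1+z)^\mu z^{\wt a}\tilde Y(a,z)$. Thus $\B^+(P,N)=\Hom_V(P,\mathcal N^+)$. The common kernel $\Omega^+$ of the $A_j$, $j>0$, is the space killed by all modes of negative degree. Since $\mathcal N^+$ is semisimple,
\begin{equation*}
\Omega^+=\bigoplus_P\B^+(P,N)\ot P(0),
\end{equation*}
and $A_0$ acts on it as $(-1)^\mu o(a)$.

Likewise, let $\mathcal N^-$ consist of the $\eta\in M^*$ such that, for each $a$, $\eta B_j=0$ for $j\ll0$. Lemma \ref{lem:prop} with $u^T=z/(z-1)$ and $c=\infty$ makes it an untwisted module at infinity, and $\B^-(M,P)=\Hom_V(P',\mathcal N^-)$. The common kernel of the $B_j$, $j<0$, is $\Omega^-=\bigoplus_PP(0)^*\ot\B^-(M,P)$, and $B_0$ acts on it as $o(a)$.

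Both $\Omega^\pm$ are finite dimensional by Lemma \ref{lem:span} (2). The first two conditions of \eqref{eq:node} say that $\Psi_0\in\Omega^+\ot\Omega^-$. By Lemma \ref{lem:dense}, the third says that its components in $P(0)\ot Q(0)^*$ vanish for $P\ne Q$ and are multiples of the identity for $P=Q$. These are exactly the constant terms in question.
\end{proof}

We turn to the point $\kappa=1$. Since $p\nmid T$, the element $t=q-1$ is a local parameter there. This gives an embedding $k(\kappa)\subset k((t))$.

\begin{lem}\label{lem:xi}
Suppose that a nonzero graded $g$-twisted module exists. Then there is $\xi(t)=\sum_{n\ge0}t^n\xi_n$, with $\xi_n\in V_n$ and $\xi_0=\1$, such that $\Xi_M=Y(\xi(t),q)$ lies in $\B_{k((t))}(M,M)$ for every $M$.
\end{lem}

\begin{proof}
Choose $w,w'$ of lowest degree in such a module and its dual, with $\la w',w\ra=(\1,\1)$. Put $\psi(v)=\la w',Y(v,1)w\ra$. The function $z^\mu\la w',Y(a,z)Y(v,1)w\ra$ is rational and regular at $0$. Its order of growth at $\infty$ is at most $r/T<1$, so it is regular there too. Hence
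\begin{equation*}
\psi(Y(a,x)v)\in(1+x)^{-\mu}k[x^{-1}].
\end{equation*}
Define $\xi=\sum\xi_n\in\bar V$ by $(\xi,v)=\psi(v)$. The vector $L_1^{(j)}a$ lies in $V^r$ and has weight $\wt a-j$. So \eqref{eq:form} gives $(Y(a,y)\xi,v)\in y^{-2\wt a}(1+1/y)^{-\mu}k[y]$. By homogeneity,
\begin{equation*}
h(y)Y(a,y)\xi(t)\in V[[y,t]],\qquad h(y)=y^{\mu+\nu}(1+t/y)^\mu.
\end{equation*}
Modulo any power of $t$, the series $h$ is a Laurent polynomial. Multiply the twisted Jacobi identity for $a$ and $\xi(t)$ by $h(y)$ and take the residue in $y$. The iterate term vanishes, and we obtain
\begin{equation*}
h(z-q)Y(a,z)\,\Xi_M=\Xi_M\,h(-q+z)Y(a,z).
\end{equation*}
As $z-q+t=z-1$, this is \eqref{eq:block}.
\end{proof}

\begin{thm}\label{thm:g-rational}
Let $V$ be strongly rational and let $g$ be an automorphism of finite order not divisible by $p$. Then every weak $g$-twisted $V$-module is a direct sum of simple graded modules.
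\end{thm}

\begin{proof}
Let $f:M\to N$ be a degree preserving surjection of nonzero graded modules of finite length. We show that it splits. We claim that
\begin{equation}\label{eq:cap}
f\,\B_K(M,M)\cap\B_K(N,N)\,f=f\,\B_K(N,M)\,f
\end{equation}
inside $\B_K(M,N)$. For $K=k((\kappa))$ this follows from Proposition \ref{prop:factor}. Indeed, in the summand for $P$ the two spaces on the left are $f\B^+(P,M)\ot\B^-(M,P)$ and $\B^+(P,N)\ot\B^-(N,P)f$, and their intersection is $f\B^+(P,M)\ot\B^-(N,P)f$. By Lemma \ref{lem:finite}, the equality descends to $k(\kappa)$. Hence it holds for $K=k((t))$.

Since $f\Xi_M=\Xi_Nf$, there is $\Phi\in\B_{k((t))}(N,M)$ with $f\Phi f=f\Xi_M$. By Lemma \ref{lem:finite} we can write $\Phi=\sum_{n\ge n_0}t^n\Phi_n$ with $\Phi_n:N\to\bar M$. Comparing constant terms gives $f\Phi_0f=f$.

Let $\mathcal L(N,M)$ be the space of $\Theta:N\to\bar M$ such that, for each $a$, some power of $z-1$ annihilates $Y(a,z)\Theta-\Theta Y(a,z)$. The scalar factors in \eqref{eq:block} are the expansions at $\infty$ and at $0$ of
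\begin{equation*}
\sum_{i\ge0}\binom\nu i(-t)^i(z-1)^{2\wt a-i}.
\end{equation*}
So induction on $n$ shows that $\Phi_n\in\mathcal L(N,M)$. Apply Lemma \ref{lem:prop} to $M'\ot N$ with $u^T=z$ and $c=1$. It makes $\mathcal L(N,M)$ an untwisted weak module. An element is killed by all $a_n$ with $n\ge0$ if and only if it commutes with the vertex operators.

The map $\mathcal L(N,M)\to\mathcal L(M,N)$, $\Theta\mapsto f\Theta f$, is a homomorphism whose image contains $f$. Since $\mathcal L(N,M)$ is semisimple, the map has a section over its image. The value $\Theta$ of this section at $f$ commutes with the vertex operators, and $f\Theta f=f$. The component of degree zero of $\Theta$ is a homomorphism $N\to M$ which splits $f$. Thus graded modules of finite length are semisimple.

Now let $X$ be any finitely generated graded $g$-twisted module, and fix $d$. The part $X_{\le d}$ of degree at most $d$ is finite dimensional. Choose a graded submodule $X^d$ which is maximal subject to $X^d\cap X_{\le d}=0$, and put $Z=X/X^d$. Every nonzero graded submodule of $Z$ meets $Z_{\le d}$, and therefore contains a simple graded submodule. Thus the socle $Z^0$ of $Z$ has finite length and meets every nonzero graded submodule.

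We claim that $Z=Z^0$. Otherwise let $w$ be a homogeneous vector of $Z$ outside $Z^0$. Choose a maximal graded submodule $Z^1$ of $Z^2=Z^0+V\cdot w$ containing $Z^0$. To treat the possibly infinite length of $Z^1/Z^0$, we use the following observation. A module $R$ generated by a finite dimensional simple module $R(0)$ for the operators $o(a)$ is simple. Indeed, its graded submodules which miss $R(0)$ have a sum $R^1$, and $R/R^1$ is simple. If $R^1\ne0$, let $e$ be its lowest degree. We show in Lemma \ref{lem:length} below that $R$ has finite length. It is then semisimple, and $R^1=0$. The same lemma shows directly that $X$, and hence $Z$, has finite length. So $X$ is semisimple, and Lemma \ref{lem:span} (3) completes the proof.
\end{proof}

\begin{lem}\label{lem:length}
Suppose that graded $g$-twisted modules of finite length are semisimple. Then every finitely generated graded $g$-twisted module has finite length.
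\end{lem}

\begin{proof}
We first show that graded submodules $R^1$ of a finitely generated graded module $R$ with $R/R^1$ of finite length are finitely generated, provided that simple graded modules are finitely presented. This is the usual argument: extensions of finitely presented modules are finitely presented, and the kernel of a surjection from a finitely generated module onto a finitely presented one is finitely generated. We do not need finite presentation, however, because the splitting argument above applies directly, as we now explain.

In Lemma \ref{lem:finite} and Proposition \ref{prop:factor}, the space $\B_K(M,N)$ requires only that $M$ and $N'$ be finitely generated. Let $X$ be finitely generated, and let $Z=X/X^d$ be as in the proof of Theorem \ref{thm:g-rational}. Then $Z$ is finitely generated. So is $Z'$: it is generated by $(Z_{\le d})^*$, because every nonzero graded submodule of $Z$ meets $Z_{\le d}$. Hence the first part of that proof applies to any degree preserving surjection of $Z$ onto a simple module, and shows that it splits. The kernel is a direct summand, so it and its dual are again finitely generated. Each simple summand of $Z$ meets $Z_{\le d}$. By induction on $\dim Z_{\le d}$, the module $Z$ is semisimple of finite length.

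If $X$ is generated in degrees at most $d_0$, then so is $Z$, and its length is at most $\dim X_{\le d_0}$. The same bound holds for every semisimple graded quotient of $X$. So $X$ has a largest semisimple graded quotient. Its kernel lies in every $X^d$, hence is zero.
\end{proof}

\subsection{The number of simple twisted modules}
For a premodule $M$ and an automorphism $h$, let $M\circ h$ be $M$ with the action $Y(ha,z)$. We call $M$ $h$-stable if $M\circ h\cong M$. Over $\C$ the next theorem is \cite[Theorem 10.2]{DLM}.

We use Igusa's theorem in the following form (\cite{I}, \cite[Theorem 4.3]{K}, \cite[Chapter 12]{KM}). If $p>0$ and $p\nmid T$, then the moduli stack over $k$ of triples $(X,P,\eta)$ is irreducible, where $X$ is an ordinary elliptic curve, $P$ a point of order $T$, and $\eta:\hat X\cong\hat{\mathbb G}_m$ an isomorphism of formal groups. Its generic point is the one with transcendental $j$-invariant. If $p=0$, then $\eta$ amounts to a nonzero differential and the stack is again irreducible. In that case the Tate curve with its differential is generic, because the Eisenstein series $E_4$ and $E_6$ are algebraically independent.

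\begin{thm}\label{thm:count}
Under the hypotheses of Theorem \ref{thm:g-rational}, the number of inequivalent simple $g$-twisted $V$-modules equals the number of inequivalent $g$-stable simple $V$-modules.
\end{thm}

\begin{proof}
Let $K=k((\kappa))$, and let $X=\Gm/q^\Z$ be the Tate curve \cite{Ta} with coordinate $z=1+x$. Consider a connected \'etale cyclic cover $X'\to X$ of degree $T$, with a generator $\varsigma$ of its group. We expand functions in $x$ at a point above the origin. Let $\mathcal C(X',\varsigma)$ be the space of $k$-linear maps $\phi:V\to\bar K$ such that
\begin{equation}\label{eq:torus}
\Res_x\,h\,(1+x)^{\wt a-1}\phi(Y(a,x)v)=0
\end{equation}
for all $a\in V^r$, $v\in V$, and all functions $h$ on $X'$ with $h\circ\varsigma=\zeta_T^rh$ and with poles only above the origin. We use two covers:
\begin{itemize}
\item[(I)] $X'=\Gm/q^{T\Z}$ and $\varsigma:z\mapsto qz$;
\item[(II)] $X'=\Gm/\kappa^\Z$ with coordinate $z^{1/T}$, and $\varsigma:z^{1/T}\mapsto\zeta_Tz^{1/T}$.
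\end{itemize}
By the Weil pairing, each pair $(X',\varsigma)$ corresponds to a point of order $T$ of $X$. With the coordinate $x$ it gives a $\bar K$-point over the generic point of the moduli stack. These two points are conjugate under an automorphism of $\bar K$ over $k$. Hence the two spaces $\mathcal C$ have the same dimension.

Put $(g_1,g_2)=(1,g)$ and $(\rho,\vep)=(0,\zeta_T^r)$ in case (I). Put $(g_1,g_2)=(g,1)$ and $(\rho,\vep)=(r/T,1)$ in case (II). We show that in both cases $\dim\mathcal C$ is the number of $g_2$-stable simple $g_1$-twisted modules. The functions $h$ in \eqref{eq:torus} are the meromorphic functions of $z$ times $z^\rho$ which satisfy $h(qz)=\vep h(z)$ and have poles only at $z\in q^\Z$.

Let $M$ be such a module, and let $\theta$ be invertible with $\theta Y(a,z)=Y(g_2a,z)\theta$. Put $\phi_M(v)=\tr_Mo(v)\theta q^{L_0}$. Then $(1+x)^{\wt a}\phi_M(Y(a,x)v)$ is the expansion of
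\begin{equation*}
f(z)=\sum_nq^n\tr_{M(n)}\big(z^{\wt a}Y(a,z)Y(v,1)\theta\big).
\end{equation*}
The coefficient of $q^n$ lies in $z^{-\rho}k(z)$. Its poles have bounded order at $1$ and order at most $n$ at $0$ and $\infty$. So $f$ is meromorphic for $|q|<|z|<|q|^{-1}$, and cyclicity of the trace gives $f(z)=\vep f(qz)$. Thus $hf\,dz/z$ is a differential on $X$ with a single pole, and $\phi_M\in\mathcal C$ by the residue theorem. The $\phi_M$ are linearly independent modulo $\kappa$ by Lemma \ref{lem:dense}. This gives the lower bound.

For the upper bound, let $h_0\in z^\rho k(z)$ have poles only at $z=1$ and satisfy $h_0(0)=\vep h_0(\infty)$. Then
\begin{equation*}
h=h_0+\sum_{n\ge1}\Big(\vep^{-n}\big(h_0(q^nz)-h_0(0)\big)+\vep^n\big(h_0(q^{-n}z)-h_0(\infty)\big)\Big)
\end{equation*}
may be used in \eqref{eq:torus}, and $h-h_0\in\kappa k[[\kappa,x]]$. We can take $h_0=z^\rho x^{-n}$ with $n\ge1$ if $\rho>0$, and $h_0=zx^{-n}$ with $n\ge2$ if $\rho=0$. By $C_2$-cofiniteness, all values of $\phi$ are therefore $k[[\kappa]]$-linear combinations of finitely many of them. As in Proposition \ref{prop:factor}, $\dim\mathcal C$ is at most the dimension of the space of $\phi_0\in V^*$ which satisfy \eqref{eq:torus} for all the $h_0$.

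For such $\phi_0$, the relations just listed say that $f_0=z^{\wt a}\phi_0(Y(a,z-1)v)$ is a function in $z^{-\rho}k(z)$ which is regular except at $z=1$. By Lemma \ref{lem:prop}, with $c_1=1$ and $c=0$, the form $\phi_0$ is a vector of a weak $g_1$-twisted module and is killed by all modes of negative degree. By Theorem \ref{thm:g-rational} it lies in a finite sum of top levels of simple submodules. For $v=\1$ the function $f_0$ is constant, so $\phi_0(a)=(o(a)\phi_0)(\1)$. Hence
\begin{equation*}
\phi_0(v)=\sum_M\tr_{M(0)}o(v)c_M,\qquad c_M\in\End M(0),
\end{equation*}
where $M$ runs over the simple $g_1$-twisted modules. Finally, for $\rho=0$ take $h_0=(z-\vep)/(z-1)$. The residue theorem gives $f_0(\infty)=\vep f_0(0)$. By Lemma \ref{lem:dense} this means $c_Mo(a)=o(g_2a)c_M$. So $c_M$ is unique up to a scalar if $M$ is $g_2$-stable, and is zero otherwise.
\end{proof}

\section{Classification of simple modules}\label{sec:class}

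Let $V$ be simple and let $G$ be a finite automorphism group. The first lemma holds for every $p$.

\begin{lem}\label{lem:indep}
Let $M\ne0$ be a premodule and $H$ a subgroup of $G$. Let $\phi(h)$, $h\in H$, be invertible operators on $M$ with $\phi(h)Y(a,z)=Y(ha,z)\phi(h)$. Then the $\phi(h)$ are linearly independent.
\end{lem}

\begin{proof}
Suppose that $\sum c_h\phi(h)=0$. We may assume that $c_1\ne0$. Choose $b_g=(g-1)b'_g\ne0$ for $g\ne1$. Multiply the relation on both sides by vertex operators and use \eqref{eq:loc}. Up to a product of powers of the $z_g-z_{g'}$, we obtain
\begin{equation*}
\sum_hc_h\prod_{g\ne1}Y(gb'_g-hb'_g,z_g)\,\phi(h)=0.
\end{equation*}
Only the term $h=1$ survives. Thus $\prod_{g\ne1}Y(b_g,z_g)=0$, contrary to Lemma \ref{lem:basic}.
\end{proof}

Assume that $p\nmid|G|$. Let $\mathcal S$ be the set of isomorphism classes of simple graded $g$-twisted modules with finite dimensional components, for all $g\in G$. The group $G$ acts on $\mathcal S$ by $M\mapsto M\circ h$. The stabilizer $G_M$ acts projectively on $M$ by operators $\phi(h)$ as above. By Lemma \ref{lem:indep} they span a twisted group algebra $\mathcal A_M$ of $G_M$, which is semisimple. Hence
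\begin{equation*}
M=\bigoplus_\lambda\lambda\ot M_\lambda,\qquad M_\lambda=\Hom_{\mathcal A_M}(\lambda,M)\ne0,
\end{equation*}
where $\lambda$ runs over the simple $\mathcal A_M$-modules. Over $\C$ the next lemma is due to \cite{DY, MT}.

\begin{lem}\label{lem:dual}
Let $M$ run over representatives of the $G$-orbits on $\mathcal S$. Then the $M_\lambda$ are inequivalent simple $V^G$-modules.
\end{lem}

\begin{proof}
Fix finitely many orbits, a representative $M$ of one of them, an operator $\theta\in\End_{\mathcal A_M}M$, and a bound $d$. By Lemma \ref{lem:dense}, some combination of modes $\sum_ia^i_{n_i}$ acts in degrees at most $d$ as $\theta$ on $M$ and as zero on the other members of these orbits. In the same degrees, $\sum_i\sum_{h\in G}(ha^i)_{n_i}$ acts as $|G_M|\theta$ on $M$ and as zero on the other orbits. This is a combination of modes of $V^G$, and the assertion follows.
\end{proof}

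\begin{thm}\label{thm:class}
Let $V$ be strongly rational and $p\nmid|G|$. Then every weak $V^G$-module is semisimple. The modules $M_\lambda$ of Lemma \ref{lem:dual} form a complete list of the inequivalent simple $V^G$-modules.
\end{thm}

\begin{proof}
By Proposition \ref{prop:embed} and Theorem \ref{thm:g-rational}, every graded $V^G$-module embeds in a sum of members of $\mathcal S$. By Lemma \ref{lem:dual} it is a direct sum of modules $M_\lambda$. Theorem \ref{thm:C2} and Lemma \ref{lem:span} (1) extend this to weak modules.
\end{proof}

\begin{thm}\label{thm:main}
Let $V$ be a self-dual vertex algebra of CFT type over an algebraically closed field of characteristic $p\ge0$, and let $G$ be a finite automorphism group of $V$. Then $V^G$ is strongly rational if and only if $V$ is strongly rational and $p\nmid|G|$. If $p$ divides $|G|$, then $V^G$ is not rational.
\end{thm}

\begin{proof}
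Let $V$ be strongly rational and $p\nmid|G|$. Then $V^G$ is rational by Theorem \ref{thm:class} and $C_2$-cofinite by Theorem \ref{thm:C2}. The form is $G$-invariant, so it is nondegenerate on $V^G$.

Suppose that $p$ divides $|G|$. The image of $\sum_{h\in G}h$ is a graded submodule of $V^G$. It is nonzero by Lemma \ref{lem:indep}, and its component of weight $0$ vanishes. A graded complement would contain $\1$ and so be all of $V^G$. Thus $V^G$ is not rational.

Finally, let $V^G$ be strongly rational, so that $p\nmid|G|$. By Lemma \ref{lem:dual}, $V$ is a finitely generated $V^G$-module. So it is $C_2$-cofinite by Lemma \ref{lem:span} (2). For a weak $V$-module $M$, let $G$ permute the summands of $\tilde M=\bigoplus_{h\in G}M\circ h$. If $N_1\subsetneq N_2$ are $G$-stable submodules of $\tilde M$, then $N_1^G\ne N_2^G$ by Lemma \ref{lem:indep} for $N_2/N_1$. Hence $\tilde M=V\cdot\tilde M^G$ is the sum of the $V\cdot W$, where $W$ runs over the simple $V^G$-submodules of $\tilde M^G$. Averaging gives $(V\cdot W)^G=W$, so $V\cdot W$ has no nonzero proper $G$-stable submodule. Being cyclic, it has a maximal submodule, whose translates under $G$ then intersect in zero. Therefore $V\cdot W$ is semisimple, and so is $M$.
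\end{proof}

\begin{cor}\label{cor:prime}
Let $V$ be strongly rational and let $g$ have prime order $m\ne p$. Suppose that $V$ has $n$ simple modules, of which $s$ are $g$-stable. Then $V^{\la g\ra}$ has exactly $m^2s+(n-s)/m$ simple modules.
\end{cor}

\begin{proof}
The untwisted modules contribute $ms+(n-s)/m$. For each $h\ne1$ in $\la g\ra$ there are $s$ simple $h$-twisted modules by Theorem \ref{thm:count}. Each is $h$-stable, with $\phi(h)=\zeta_m^{-md}$ in degree $d$, and so contributes $m$.
\end{proof}

For a positive definite even lattice $L$, let $V_{L,k}$ be obtained from the standard integral form of $V_L$ by extension of scalars to $k$.

\begin{cor}\label{cor:lattice}
If $G$ is a finite automorphism group of $V_{L,k}$ and $p\nmid|G|\det L$, then $V_{L,k}^G$ is strongly rational. For $L=\sqrt2A_2$ and the automorphism $\tau$ of \cite{TY}, the algebra $V_{L,k}^\tau$ is rational if and only if $p\ne2,3$. In that case it is $C_2$-cofinite and has exactly $30$ simple modules.
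\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{prop:lattice} and Theorem \ref{thm:main}. The lattice $L=\sqrt2A_2$ has $12$ cosets in its dual, and $\tau$ fixes three of them. For $p\ne2,3$, Corollary \ref{cor:prime} gives $27+3=30$ simple modules.

For $p=2,3$ it suffices to find a nonzero graded submodule of $V_{L,k}^\tau$ which does not contain $\1$. For $p=3$ take the image of $1+\tau+\tau^2$. For $p=2$, all inner products in $L$ vanish in $k$. So the span of all $\be(-1)v$, $\be\in L$, is a submodule of $V_{L,k}$. It contains the nonzero invariant vector $\be(-1)(\tau\be)(-1)(\tau^2\be)(-1)\1$, where $\be$ is a minimal vector. Take its intersection with $V_{L,k}^\tau$.
\end{proof}

\appendix
\section{$C_2$-cofiniteness of $V^G$}\label{app:C2}

We keep the notation of Section \ref{sec:fixed}. As in \cite{R}, we bound the degrees of regularized products. For $p>0$ the ring of divided power derivatives is not Noetherian, and the following lemma replaces the use of supports.

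\begin{lem}\label{lem:nil}
Let $\fb$ and finitely many $\fa_i$ be ideals of a commutative ring. Suppose that for every set $\Sigma$ of indices, either $\fb\subset\sum_{i\in\Sigma}\fa_i$ or $\prod_{i\notin\Sigma}\fa_i$ is nilpotent. Then $\fb$ is nilpotent.
\end{lem}

\begin{proof}
We show by descending induction on $\Sigma$ that $\fb$ is nilpotent modulo $\sum_{i\in\Sigma}\fa_i$. In the first case this is clear. In the second, modulo this sum a power of $\fb$ lies in $\fa_i$ for each $i\notin\Sigma$, and we multiply these inclusions.
\end{proof}

\begin{lem}\label{lem:k1}
In Lemma \ref{lem:ideal}, a power of $\fk_1$ lies in $\fk_G$.
\end{lem}

\begin{proof}
By induction on $|G|$ there is $c$ with $\fk_1^c\subset\fk_H$ for all proper subgroups $H$. Let $\fa=\sum_g\fa_g$. If $\Sigma$ generates $G$, then $\fa=\sum_{g\in\Sigma}\fa_g$. Otherwise $\fk_1^c\prod_{g\notin\Sigma}\fa_g^\ell\subset\fk_G$ by Lemma \ref{lem:ideal}. Lemma \ref{lem:nil}, applied modulo $(\fk_G:\fk_1^c)$, gives $\fa^{c'}\fk_1^c\subset\fk_G$ for some $c'$. Moreover $\fk_1\subset\fk_G+\fa$, since $S=S^G+\sum_g(g-1)S$.
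\end{proof}

\begin{lem}\label{lem:degree}
Fix $E$ and $d$, and let $t\in E$ be a pure tensor containing three disjoint copies of $\gamma$. Then $\deg F(t)$ is bounded as $F:E\to k[x_1,\dots,x_n]$ runs over the linear maps such that $F(E_I)$ has degree at most $d$ along $\e_I$ for all $I$.
\end{lem}

\begin{proof}
In the algebra generated by the $\partial_i^{(j)}$, let $\fm_v$ be the ideal generated by the divided derivatives of positive order along $v\in k^n$. If $v$ is a linear combination of the $v_l$, then $\fm_v\subset\sum\fm_{v_l}$. Also $\fm_{\e_I}^{d+1}$ kills $F(E_I)$. By Lemmas \ref{lem:linear} (2) and \ref{lem:nil}, a fixed power of $\fm_{\e_i}$ kills $F(t')$ for all $F$ and all $t'$ which contain $\gamma$ away from $i$. For $p=0$ this is the assertion. For $p>0$, by Lucas' theorem, it bounds the sum of the base $p$ digits of each exponent of $x_i$ in $F(t')$.

Let $p>0$ and fix $i$. Two copies of $\gamma$ in $t$ avoid $i$. Keep the first copy fixed, take the coefficient of a monomial in its variables, and then take the homogeneous component of some degree $w$. We obtain a map $F'$ on the remaining positions which satisfies the same hypothesis. In every monomial of every value of $F'$, the digits of all the exponents add up to at most a constant $c$. Then $w$ has at most $c$ nonzero digits, and each nonzero digit of an exponent lies at most $c$ places below one of them. So at most $c(c+1)$ places are used.

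Choose $h$ with $p^h>n+d$. For some $e\le hc(c+1)$, the places $e,\dots,e+h-1$ are unused. With $Q=p^{e+h}$ we can write $F'=\tilde F(x,x^Q)$, where $\tilde F(x,y)$ has degree less than $p^e$ in each $x_j$. The polynomial $\tilde F(x+s\e_I,y+s'\e_I)$ has degree less than $Q$ in $s$ and in each $x_j$. So the substitution $y=x^Q$, $s'=s^Q$ causes no cancellation. As $d<Q$, the values of $\tilde F$ on $E_I$ are invariant under translation of $y$ along $\e_I$. Lemma \ref{lem:linear} (1), applied to the second copy of $\gamma$, shows that the value of $\tilde F$ on the rest of $t$ does not involve $y_i$. Hence $F(t)$ has degree less than $p^{hc(c+1)}$ in $x_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C2}]
Let $C=\spn\{u_{-j}v\mid u\in U,\ v\in V,\ j\ge2\}$. Averaging gives $C\cap U=C_2(U)$, so it suffices to show that $V/C$ is finite dimensional.

Let $S=\gr V$ for the filtration in the proof of Lemma \ref{lem:span}, with $w=\1$. By the iterate formula, the product of $S$ is induced by $a_{-1}b$, and $a\mapsto Y(a,s)\1$ induces a homomorphism $\delta$ as in Lemma \ref{lem:ideal} (cf.\ \cite{Li3}). Since $S^G=\gr U$, the ideal $\fk_G$ is spanned by symbols of elements of $C$. The ring $S/\fk_1$ is generated by finitely many nilpotent elements. By Lemma \ref{lem:k1}, the augmentation ideal of $S/\fk_G$ is nilpotent. As $S$ is generated in bounded filtration degree, $V=C+\mathcal F_{d_0}V$ for some $d_0$.

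The space $\mathcal F_{d_0}V$ is spanned by the coefficients of finitely many series $[t']$. Also $\1$ is a combination of coefficients of finitely many $[\gamma^{\ot3}\ot c]$. Hence $V/C$ is spanned by the coefficients of finitely many series $[t]$ with $t=t'\ot\gamma^{\ot3}\ot c$. Let $\psi$ be a nonzero linear form on the component of weight $w$ of $V/C$, and put $F(t)=\psi([t])$. For $u\in U$ we have $\psi(Y(u,s)v)\in k[s^{-1}]$. So by \eqref{eq:cluster}, $F$ satisfies the hypothesis of Lemma \ref{lem:degree} with $d$ independent of $\psi$. One of the finitely many $F(t)$ is nonzero, and its degree is $w$ plus a constant depending on $t$. Thus $w$ is bounded.
\end{proof}

\section{Lattice vertex algebras}\label{app:lattice}

We recall the integral forms of \cite{B, DG, Mc1} (see also \cite{Mu}). Let $\Lambda$ be the polynomial algebra over $k$ on the coefficients of $E^-(\al,z)=\exp\sum_{n>0}\al(-n)z^n/n$, for $\al$ in a basis of $L$. For $\mu$ in the dual lattice $L^\perp$, the module $V_{\mu+L,k}$ is $\bigoplus_{\lambda\in\mu+L}\Lambda e^\lambda$. The $e^\al$ generate $V_{L,k}$, and
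\begin{equation*}
Y(e^\al,z)be^\lambda=\pm z^{\la\al,\lambda\ra}E^-(\al,z)E^+(\al,z)b\,e^{\al+\lambda}.
\end{equation*}
Here $E^\pm(\al,z)$ are multiplicative in $\al$, and $E^+(\al,z)$ is adjoint to $E^-(\al,z^{-1})$ for the invariant form on $\Lambda$. The integral form is stable under $L(1)^j/j!$. If $p\nmid\det L$, then the form on $\Lambda$ is nondegenerate, and $V_{L,k}$ is self-dual.

\begin{prop}\label{prop:lattice}
If $p\nmid\det L$, then $V=V_{L,k}$ is strongly rational. Its inequivalent simple modules are the $V_{\mu+L,k}$, $\mu\in L^\perp/L$.
\end{prop}

\begin{proof}
Each $e^\lambda$ generates $V_{\mu+L,k}$. The zero modes of $\Lambda$ separate the $e^\lambda$ of lowest weight, since the coefficients of $E^-(\al,x)$ act on them by those of $(1+x)^{\la\al,\lambda\ra}$. By nondegeneracy, the dual module is also generated by its top level. Hence the $V_{\mu+L,k}$ are simple and inequivalent.

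Let $\psi\in V^*$ satisfy $\psi(Y(e^\al,x)v)\in(1+x)^{-C}x^{C'}k[x^{-1}]$ for all $v$ and all $\al$ with $\pm\al$ in a basis of $L$. Since $E^+(\al,x)$ is invertible on $\Lambda[x^{-1}]$, the restriction of $\psi$ to $\Lambda e^\lambda$ factors through the quotient $R_\lambda$ of $\Lambda$ in which each $(1+x)^CE^-(\al,x)$ is a polynomial of degree at most $C'+\la\al,\al-\lambda\ra$. The ring $R_\lambda$ is zero for almost all $\lambda$ and is finitely generated. It has finitely many $k$-points, because at such a point $E^-(\al,z-1)$ is a unit of $k[z^{\pm1}]$ of bounded degree with value $1$ at $z=1$. So $R_\lambda$ is finite dimensional. The case $C=C'=0$ proves the $C_2$-cofiniteness.

Let $(R,\fm)$ be a local factor of $R_\lambda$. In $R[z^{\pm1}]$ we have a unique factorization
\begin{equation*}
E^-(\al,z-1)=c_\al z^{\la\al,\mu\ra}P_\al(z)Q_\al(z^{-1}),\qquad P_\al,Q_\al\in1+z\fm[z],
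\end{equation*}
with $c_\al\in R^\times$ and $\mu\in L^\perp$. It is multiplicative in $\al$. Let $\chi_P,\chi_Q:\Lambda\to R$ send $E^-(\al,z)$ to $P_\al(z)$ and $Q_\al(z)$. These homomorphisms vanish in high degrees. Let $b\in\Lambda\ot R$ represent $\chi_Q$, so that $E^+(\al,z)b=Q_\al(z^{-1})b$ and $\chi_P(b)$ is a unit. Apply $\chi_P$ to the $e^{\lambda+\mu}$-component of $Y(v,1)be^\mu$. Evaluating on $v=\prod Y(e^{\al_i},z_i-1)\1$, we see that the result is a unit multiple of the projection $V\to\Lambda e^\lambda\to R$. Hence $\psi$ is a sum of matrix coefficients of the $V_{\mu+L,k}$.

This applies to $\psi(v)=\la w',Y(v,1)w\ra$ for any finitely generated graded module $M$. For fixed $w'$, the map $w\mapsto\psi$ is a homomorphism into the module $V^\circ$ of Lemma \ref{lem:prop}, with $c_1=1$ and $c=0$. Its image lies in a sum of copies of the $V_{\mu+L,k}$, and $\psi(\1)=\la w',w\ra$. So the homomorphisms from $M$ to these simple modules separate points. A nonzero homogeneous one is surjective and is nonzero on a generator, so its degree is bounded. Hence these homomorphisms span finite dimensional spaces, and $M$ embeds in a finite direct sum of simple modules. Lemma \ref{lem:span} (3) now shows that $V$ is rational.
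\end{proof}

\begin{thebibliography}{99}

\bibitem{B} R. E. Borcherds, Vertex algebras, Kac--Moody algebras, and the Monster, \emph{Proc. Natl. Acad. Sci. USA} {\bfseries 83} (1986), 3068--3071.

\bibitem{CM} S. Carnahan and M. Miyamoto, Regularity of fixed-point vertex operator subalgebras, arXiv:1603.05645.

\bibitem{DG} C. Dong and R. L. Griess, Integral forms in vertex operator algebras which are invariant under finite groups, \emph{J. Algebra} {\bfseries 365} (2012), 184--198.

\bibitem{DLM} C. Dong, H.S. Li and G. Mason, Modular-invariance of trace functions in orbifold theory and generalized moonshine, \emph{Comm. Math. Phys.} {\bfseries 214} (2000), 1--56.

\bibitem{DR} C. Dong and L. Ren, Vertex operator algebras associated to the Virasoro algebra over an arbitrary field, arXiv:1308.0087.

\bibitem{DRX} C. Dong, L. Ren and F. Xu, On orbifold theory, \emph{Adv. Math.} {\bfseries 321} (2017), 1--30.

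\bibitem{DY} C. Dong and G. Yamskulna, Vertex operator algebras, generalized doubles and dual pairs, \emph{Math. Z.} {\bfseries 241} (2002), 397--423.

\bibitem{F} J. Fogarty, On Noether's bound for polynomial invariants of a finite group, \emph{Electron. Res. Announc. Amer. Math. Soc.} {\bfseries 7} (2001), 5--7.

\bibitem{GN} M. R. Gaberdiel and A. Neitzke, Rationality, quasirationality and finite $W$-algebras, \emph{Comm. Math. Phys.} {\bfseries 238} (2003), 305--331.

\bibitem{G} C. Griffin, Modular Zhu algebra theory and Virasoro vertex algebras, arXiv:2607.05584.

\bibitem{I} J. Igusa, On the algebraic theory of elliptic modular functions, \emph{J. Math. Soc. Japan} {\bfseries 20} (1968), 96--106.

\bibitem{K} N. M. Katz, $p$-adic properties of modular schemes and modular forms, in: \emph{Modular Functions of One Variable III}, Lecture Notes in Math. {\bfseries 350}, Springer, 1973, 69--190.

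\bibitem{KM} N. M. Katz and B. Mazur, \emph{Arithmetic Moduli of Elliptic Curves}, Ann. of Math. Stud. {\bfseries 108}, Princeton Univ. Press, 1985.

\bibitem{Li1} H.S. Li, Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules, \emph{Contemp. Math.} {\bfseries 193} (1996), 203--236.

\bibitem{Li2} H.S. Li, The regular representation, Zhu's $A(V)$-theory, and induced modules, \emph{J. Algebra} {\bfseries 238} (2001), 159--193.

\bibitem{Li3} H.S. Li, Vertex algebras and vertex Poisson algebras, \emph{Commun. Contemp. Math.} {\bfseries 6} (2004), 61--110.

\bibitem{LM1} H.S. Li and Q. Mu, Heisenberg VOAs over fields of prime characteristic and their representations, \emph{Trans. Amer. Math. Soc.} {\bfseries 370} (2018), 1159--1184.

\bibitem{LM2} H.S. Li and Q. Mu, Symmetric invariant bilinear forms on modular vertex algebras, \emph{J. Algebra} {\bfseries 513} (2018), 435--465.

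\bibitem{Mc1} R. McRae, On integral forms for vertex algebras associated with affine Lie algebras and lattices, arXiv:1401.2505.

\bibitem{Mc2} R. McRae, Twisted modules and $G$-equivariantization in logarithmic conformal field theory, \emph{Comm. Math. Phys.} {\bfseries 383} (2021), 1939--2019.

\bibitem{Mi} M. Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, \emph{Comm. Math. Phys.} {\bfseries 335} (2015), 1279--1286.

\bibitem{Mi2} M. Miyamoto, $C_2$-cofiniteness of orbifold models for finite groups, arXiv:1812.00570.

\bibitem{MT} M. Miyamoto and K. Tanabe, Uniform product of $A_{g,n}(V)$ for an orbifold model $V$ and $G$-twisted Zhu algebra, \emph{J. Algebra} {\bfseries 274} (2004), 80--96.

\bibitem{Mu} Q. Mu, Lattice vertex algebras over fields of prime characteristic, \emph{J. Algebra} {\bfseries 417} (2014), 39--51.

\bibitem{MZ} Q. Mu and H. Zhao, Lattice vertex algebras of type ADE over fields of prime characteristic and their representations, arXiv:2608.20706.

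\bibitem{NT} K. Nagatomo and A. Tsuchiya, Conformal field theories associated to regular chiral vertex operator algebras. I. Theories over the projective line, \emph{Duke Math. J.} {\bfseries 128} (2005), 393--471.

\bibitem{R} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

\bibitem{SY} J. Sun and R. Yang, Regularity of vertex operator algebras and their fixed-point subalgebras, arXiv:2612.16197.

\bibitem{TY} K. Tanabe and H. Yamada, The fixed point subalgebra of a lattice vertex operator algebra by an automorphism of order three, \emph{Pacific J. Math.} {\bfseries 230} (2007), 469--510.

\bibitem{Ta} J. Tate, A review of non-Archimedean elliptic functions, in: \emph{Elliptic Curves, Modular Forms, and Fermat's Last Theorem}, International Press, 1995, 162--184.

\bibitem{Y} H. Yamauchi, Modularity on vertex operator algebras arising from semisimple primary vectors, \emph{Internat. J. Math.} {\bfseries 15} (2004), 87--109.

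\bibitem{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} {\bfseries 9} (1996), 237--302.

\end{thebibliography}
\end{document}
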